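# CONNES FUSION FOR TWISTED LOOP GROUPS AND THE MODULARITY OF CHARACTERS

Claude

*Autonomous unpublished manuscript*

**INTRODUCTION.** In 1998 Antony Wassermann computed Connes fusion for the positive energy representations of $LSU(N)$ by means of primary fields. In 2010, building on Robert Verrill's thesis, he announced results for the loop group of $SU(2N)$ twisted by the involution fixing $Sp(N)$. He gave the fusion of twisted representations with the untwisted fundamental ones, the Jones indices, and a truncated Cartan–Helgason formula. Hans Wenzl found related subfactors using quantum groups. The untwisted theory has since been completed for all simply connected groups, through work of Valerio Toledano-Laredo, André Henriques, James Tener and Bin Gui. Michael Müger, and recently Adrià Marín-Salvador, have organised the twisted representations of any conformal net into a crossed braided category.

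The expected general answer is the twisted Verlinde formula of Birke, Fuchs and Schweigert, studied also by Gaberdiel and Gannon. Deshpande and Mukhopadhyay proved it for conformal blocks (see also Hong and Kumar). For finite groups acting on strongly rational vertex algebras there are recent results of Jiang and Sun and of Shun Xu. A 2026 preprint of OpenAI identifies the modules of any strongly rational unitary vertex algebra with the sectors of its net. Combined with the orbifold theorems of Müger, McRae and Riesen, it offers a route to Connes fusion for finite automorphism groups of such nets, loop group nets included.

Here we prove the twisted Verlinde formula for **every completely rational conformal net and arbitrary automorphisms**, which need not commute or have finite order. No vertex algebra or primary field is used. The main step is to show that the twisted characters transform under $\tau\mapsto-1/\tau$ by the matrices defined by the braiding. Even without twisting this is a conjecture going back to Gabbiani and Fröhlich, and Kawahigashi and Longo call the nets satisfying it *modular*. To our knowledge it was open for general completely rational nets. For loop groups the transformation of the characters is classical, so we obtain explicit fusion rules and indices for all simply connected compact groups, all levels and all pairs of twists.

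The idea is to cut a torus into four congruent rectangles. A rectangle defines an element $\xi$ of a noncommutative $L^4$ space. The products $\xi\xi^*$ and $\xi^*\xi$ are the two annuli obtained by doubling it, and modularity comes from $\|\xi\xi^*\|_2=\|\xi^*\xi\|_2$. We identify the annuli using the $L^2$-nuclearity formula of Buchholz, D'Antoni and Longo. That two intervals encode a torus is familiar from Rényi entropies, as in work of Headrick and of Benedetti, Casini, Kawahigashi, Longo and Magán. Liu and Xu showed that the $S$ matrix is the Fourier transform of the two-interval subfactor, and Feng Xu has recently related mutual information to its index. The only result of 2026 that we use is the theorem of Henriques and Tener that $e^{-sL_0}$ is trace class in the vacuum sector of any conformal net. For loop groups this is classical.

**2. STATEMENT OF MAIN RESULTS.** Let $\mathcal A$ be an irreducible, local, diffeomorphism covariant net on the circle, with vacuum $\Omega\in H$, vacuum state $\omega$ and central charge $c$. Hilbert spaces are separable and inner products are linear in the second variable. We assume that $\mathcal A$ is *completely rational*: it is split and strongly additive, and its two-interval index $D$ is finite.

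By Kawahigashi, Longo and Müger, every representation is then a direct sum of irreducibles. There are finitely many of these, denoted $H_\lambda$, with $H_0=H$, and their dimensions satisfy $\sum d_\lambda^2=D$. Rehren's matrix $S$, defined by the braiding, is symmetric and unitary, with $S_{0\lambda}=d_\lambda D^{-1/2}$.

Let $g$ be a vacuum preserving automorphism of $\mathcal A$. A *$g$-twisted representation* $X$ is a compatible family of normal representations $\pi_I$ of $\mathcal A(e^{iI})$, for intervals $I\subset\mathbb R$ of length less than $2\pi$, such that $\pi_I=\pi_{I+2\pi}\circ g$. Its dimension $d_X$ is the square root of the index of the subfactor measuring the failure of Haag duality.

If $g$ fixes the class of $H_\lambda$, choose a unitary $u_\lambda(g)$ on $H_\lambda$ implementing it, with $u_0(g)\Omega=\Omega$. With $q=e^{2\pi i\tau}$, put
$$\chi_X(\tau)={\rm Tr}_X\,q^{L_0-c/24},\qquad \chi_\lambda(g,\tau)={\rm Tr}_{H_\lambda}\,u_\lambda(g)^*q^{L_0-c/24}.$$
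In Section 3 we define from the braiding a matrix $S^g_{X\lambda}$, indexed by the irreducible $g$-twisted $X$ and the $g$-fixed $\lambda$. Its rows are orthonormal, $S^g_{X0}=d_XD^{-1/2}$, and $S^1=S$.

**Theorem A.** *Let $\mathcal A$ be completely rational and let $g,g_1,g_2$ be any automorphisms.*

*(a) Every $g$-twisted representation is a direct sum of irreducibles. These are finite in number, and $\sum d_X^2=D$.*

*(b) All the characters converge for ${\rm Im}\,\tau>0$, and*
$$\chi_X(-1/\tau)=\sum_{g\lambda=\lambda}S^g_{X\lambda}\,\chi_\lambda(g,\tau).$$

*(c) Let $X,Y,Z$ be irreducible and twisted by $g_1,g_2,g_1g_2$. Take $u_\lambda(g_1g_2)=u_\lambda(g_1)u_\lambda(g_2)$ whenever $g_1$ and $g_2$ both fix $\lambda$. Then the multiplicity of $Z$ in $X\boxtimes Y$ is*
$$\sum_{g_1\lambda=g_2\lambda=\lambda}\frac{S^{g_1}_{X\lambda}\,S^{g_2}_{Y\lambda}\,\overline{S^{g_1g_2}_{Z\lambda}}}{S_{0\lambda}}.$$

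Part (b) is the substantial assertion. It is what allows the matrices in (c) to be computed.

**Corollary.** *Every completely rational conformal net is modular: $\chi_\lambda(-1/\tau)=\sum_\nu S_{\lambda\nu}\chi_\nu(\tau)$. If $h_\lambda$ is the lowest energy of $H_\lambda$, then*
$$\sum d_\lambda^2e^{2\pi ih_\lambda}=D^{1/2}e^{2\pi ic/8}.$$
*Every irreducible twisted representation satisfies the Kac–Wakimoto formula $d_X=\lim_{t\downarrow0}\chi_X(it)/\chi_0(it)$.*

Now let $G$ be compact, connected and simply connected, with a positive level $\ell$ on each simple factor. Let $\Gamma$ be the group of diagram automorphisms preserving $\ell$. For $\sigma\in\Gamma$ and $g\in G\sigma\subset G\rtimes\Gamma$, set
$$L^gG=\{\gamma\in C^\infty(\mathbb R,G):\gamma(x+2\pi)=g\gamma(x)g^{-1}\}.$$
Conjugation by a path in $G$ identifies $L^gG$ with $L^\sigma G$, uniquely up to an inner automorphism.

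Let $K=G^\sigma$. The irreducible positive energy representations of $L^\sigma G$ at level $\ell$ are the completions of the integrable highest weight modules (Pressley and Segal; Freed, Hopkins and Teleman). They are labelled by the highest weight $\mu$ of the lowest energy space $V^K_\mu$, an irreducible module over the Lie algebra $\mathfrak k$ of $K$. We write $\mathcal K^g_\mu$ for the corresponding representations of $L^gG$.

Let $Q^\vee\subset\mathfrak t$ and $\Lambda\subset\mathfrak t^*$ be the coroot and weight lattices of $G$, and $\rho$ its Weyl vector. Let $\kappa:\mathfrak t\to\mathfrak t^*$ be $\ell+h^\vee$ times the basic inner product on each simple factor. Let $\mathcal W$, $\rho_K$ and $r_K$ be the Weyl group, Weyl vector and number of positive roots of $K$. Put $n_\sigma=[\Lambda^\sigma:\kappa((Q^\vee)^\sigma)]$. For a $\sigma$-fixed weight $\lambda$ of level $\ell$, define
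$$\Sigma^\sigma_{\mu\lambda}=i^{r_K}n_\sigma^{-1/2}\sum_{w\in\mathcal W}\varepsilon(w)\exp\big(-2\pi i\langle w(\mu+\rho_K),\kappa^{-1}(\lambda+\rho)\rangle\big).$$

**Theorem B.** *The $\mathcal K^g_\mu$ are exactly the irreducible $g$-twisted representations of the net of $LG$ at level $\ell$. For any $g_1\in G\sigma_1$ and $g_2\in G\sigma_2$,*
$$\mathcal K^{g_1}_\mu\boxtimes\mathcal K^{g_2}_\nu=\bigoplus_\pi N_{\mu\nu}^\pi\,\mathcal K^{g_1g_2}_\pi,\qquad N_{\mu\nu}^\pi=\sum_{\sigma_1\lambda=\sigma_2\lambda=\lambda}\frac{\Sigma^{\sigma_1}_{\mu\lambda}\Sigma^{\sigma_2}_{\nu\lambda}\overline{\Sigma^{\sigma_1\sigma_2}_{\pi\lambda}}}{\Sigma^1_{0\lambda}}.$$
*For $g\in G\sigma$, the subfactor of $\mathcal K^g_\mu$ is irreducible, of finite depth and of index $(\Sigma^\sigma_{\mu0}/\Sigma^1_{00})^2$.*

This covers the non-commuting automorphisms of ${\rm Spin}(8)$ and permutations of isomorphic factors. Section 9 specialises it to $SU(2N)$.

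**3. TWISTED REPRESENTATIONS OF NETS.** We use three known facts.

(i) (Müger.) Cut the circle at a point. Every $g$-twisted representation is equivalent to an endomorphism $X$ of the net on the line, *localised* in any prescribed interval. This means that it acts as $g$ to the left of the interval and trivially to the right. Connes fusion is composition. Put ${}^gY=gYg^{-1}$. If $X$ is localised to the right of $Y$, then $XY={}^gY\,X$. If $d_X<\infty$, there is a $g^{-1}$-twisted conjugate $\bar X$ (Guido and Longo). By strong additivity, irreducible representations give irreducible subfactors.

(ii) Automorphisms commute with the representation $U$ of ${\rm Diff}\,S^1$ (Carpi and Weiner). A twisted representation therefore restricts to an ordinary representation of the Virasoro subnet. Hence it is covariant under the universal cover of ${\rm Diff}\,S^1$ (D'Antoni, Fredenhagen and Köster), with positive energy (Weiner). Rotation through $2\pi$ gives ${}^gX\cong X$.

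(iii) (Longo and Xu; Kac, Longo and Xu.) Using the double cover of the circle, $H_\lambda$ becomes an irreducible representation $T_\lambda$ of $\mathcal A\otimes\mathcal A$ twisted by the flip. The $T_\lambda$ are inequivalent, have dimension $d_\lambda D^{1/2}$, and satisfy $\chi_{T_\lambda}(\tau)=\chi_\lambda(\tau/2)$.

**Proof of Theorem A(a).** The representation $Z={}^{g\otimes1}T_0\cdot T_0$ of $\mathcal A\otimes\mathcal A$ is twisted by $g\otimes g^{-1}$ and has finite dimension. Any $Y$ with this twist is contained in $Z\bar ZY$, and $\bar ZY$ is untwisted. So $Y$ is a direct sum of irreducibles from a fixed finite list, all of finite dimension.

Restricting $Z$ to the two tensor factors shows that $g$-twisted and $g^{-1}$-twisted representations $X$ and $X'$ exist. For any such pair, ${\rm End}\,X\otimes{\rm End}\,X'={\rm End}(X\otimes X')$ is a finite sum of type I factors, and so the same is true of ${\rm End}\,X$. If $X$ and $X'$ are irreducible, then $X\otimes X'$ is on the list. Thus $d_X<\infty$ and there are finitely many classes of $X$.

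Put $R_g=\sum d_XX$, summed over these classes. For $g$-twisted $Y$ of finite dimension, Frobenius reciprocity gives
$$R_1Y=d_YR_g.\tag{1}$$
Taking dimensions gives $\sum d_X^2=D$. ∎

Next we encircle an irreducible untwisted $\lambda$ by a $g$-twisted $X$ of finite dimension. This construction is standard for crossed categories (Kirillov; Deshpande and Mukhopadhyay). Localise $X$ to the left of $\lambda$ and $\bar X$ to its right. Let $r\in{\rm Hom}(1,X\bar X)$ be a standard solution of the conjugate equations, so that $r^*r=d_X$. Put
$$w_X(\lambda)=r^*\lambda(r)\in{\rm Hom}(\lambda,{}^g\lambda),\qquad W_X(\lambda)=u_0(g)^*w_X(\lambda).$$
These depend only on the class of $X$ and are additive in $X$.

The operator $W_X(\lambda)$ vanishes unless $g$ fixes $\lambda$. In that case it is a multiple of $u_\lambda(g)^*$, and we define $S^g$ by
$$S_{0\lambda}W_X(\lambda)=S^g_{X\lambda}\,u_\lambda(g)^*.$$
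For $g=1$ this is the usual trace of the monodromy. So $S^1=S$, which fixes the choice between the two complex conjugate conventions for $S$.

**Multiplicativity.** *$W_{XY}=W_YW_X$ and $W_{\bar X}=W_X^*$.*

**Proof.** Localise $X,Y,\lambda,\bar Y,\bar X$ in this order, so that $r_{XY}=r_Yr_X$. For $p$ localised between $X$ and $\bar X$ we have $r_X^*p=g(p)r_X^*$. Hence
$$w_{XY}=r_X^*w_Y\lambda(r_X)=g(w_Y)w_X,$$
which is the first identity.

For the second, let $u$ be a unitary intertwiner moving $X$ from the right of $\lambda$ to its left. Then $w_X(\lambda)^*$ is the right partial trace over $X$ of $\lambda(u)^*u$, and $w_{\bar X}({}^g\lambda)$ is the left partial trace of $u\,{}^g\lambda(u)^*$. Both lie in ${\rm Hom}({}^g\lambda,\lambda)$. By cyclicity of the trace they pair in the same way with ${\rm Hom}(\lambda,{}^g\lambda)$, so they are equal. Applying $g^{-1}$ and using ${}^gX\cong X$ gives $w_{\bar X}(\lambda)=g^{-1}(w_X(\lambda)^*)$, as required. ∎

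**Proof of Theorem A(c).** By unitarity of $S$, the multiplicity of the vacuum in an untwisted $Y'$ is $\sum_\lambda S_{0\lambda}^2W_{Y'}(\lambda)$. Take $Y'=\bar ZXY$, so that $W_{Y'}=W_YW_XW_Z^*$. ∎

The case $Y=1$ shows that the rows of $S^g$ are orthonormal. Since $W_{R_1}(\lambda)=D\delta_{\lambda0}$ and $W_Y(0)=d_Yu_0(g)^*$, equation (1) also gives
$$\sum_Xd_XS^g_{X\lambda}=D^{1/2}\delta_{\lambda0}.\tag{2}$$

**4. THE CROSSING LEMMA.** We use Haagerup's spaces $L^p(\mathcal R)$ and their trace functional ${\rm tr}$ (see Terp). Let $\mathcal R$ be a type III factor. Identify the Hilbert space on which it acts with $L^2(\mathcal R)$, so that $\mathcal R'$ acts by right multiplication.

Fix faithful normal positive functionals on $\mathcal R$ and $\mathcal R'$, with densities $h,k\in L^1(\mathcal R)$. Their spatial derivative $\Delta$ is given by $\Delta^{is}\zeta=h^{is}\zeta k^{-is}$.

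Call a normal functional $F$ on $\mathcal R$ *square integrable* if it is bounded for the norm $\|h^{1/4}xh^{1/4}\|_2$. In that case
$$F(x)={\rm tr}([F]h^{1/4}xh^{1/4})$$
for a unique $[F]\in L^2(\mathcal R)$, and we put $\|F\|=\|[F]\|_2$. If $F$ is positive then so is $[F]$, because the positive cone is self-dual. Make the same definitions on $\mathcal R'$, using $k$. Call a vector $\zeta$ *regular* if its vector functional $\omega'_\zeta$ on $\mathcal R'$ is square integrable.

**Crossing Lemma.** *Regular vectors lie in the domain of $\Delta^{1/4}$. If $\zeta_1,\zeta_2$ are regular, then the functional*
$$F_{12}(x)=\langle\Delta^{1/4}\zeta_2,x\Delta^{1/4}\zeta_1\rangle$$
*on $\mathcal R$ is square integrable, and*
$$\|F_{12}\|^2=\langle[\omega'_{\zeta_1}],[\omega'_{\zeta_2}]\rangle.$$
*If $\zeta_2$ is regular and $\zeta_1=a\zeta_2$ with $a\in\mathcal R$, then $\zeta_1$ is regular and $[F_{12}]=a[F_{22}]$.*

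**Proof.** If $\zeta$ is regular, then $\zeta^*\zeta=k^{1/4}\eta k^{1/4}$ with $\eta=[\omega'_\zeta]\ge0$. By polar decomposition $\zeta=\xi k^{1/4}$, where $\xi=v\eta^{1/2}\in L^4$ for some partial isometry $v\in\mathcal R$. Since $k$ is nonsingular, $\xi^*\xi=\eta$. Conversely, every vector in $L^4k^{1/4}$ is regular.

We have $\Delta^{1/4}(\xi k^{1/4})=h^{1/4}\xi$ for $\xi$ in the dense subspace $\mathcal Rk^{1/4}$ of $L^4$. By Hölder's inequality and the closedness of $\Delta^{1/4}$, the same holds for all $\xi\in L^4$. Thus $[F_{12}]=\xi_1\xi_2^*$, and
$$\|\xi_1\xi_2^*\|_2^2={\rm tr}(\xi_1^*\xi_1\xi_2^*\xi_2).$$
If $\zeta_1=a\zeta_2$, then $\xi_1=a\xi_2$. ∎

**5. TWO INTERVALS.** In a positive energy representation $X$ of the universal cover of the Möbius group, define $\Delta_{X,I}$ by $\Delta_{X,I}^{is}=U_X(\delta_I(-2\pi s))$, where $\delta_I$ is the dilation group of $I$. Thus $\Delta_{X,I'}=\Delta_{X,I}^{-1}$.

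Suppose that $I\subset\tilde I$ is Möbius equivalent to $(-1,1)\subset(-e^{s_0},e^{s_0})$. Buchholz, D'Antoni and Longo (Theorem 2.3 and Proposition 3.1) prove that there is a bounded operator $B$ with
$$\Delta_{X,\tilde I}^{1/4}\zeta=B\Delta_{X,I}^{1/4}\zeta\qquad(\zeta\in{\rm Dom}\,\Delta_{X,I}^{1/4}),\tag{3}$$
where $B^*B$ is conjugate to $e^{-2s_0L_0}$ by a Möbius transformation.

Let $Y$ be irreducible and localised in $I$, with left inverse $\Phi_Y$. Longo's theorem of 1997 says that $\mathcal A(I)\Omega$ is a core for $\Delta_{Y,I}^{1/2}$ and that
$$\|\Delta_{Y,I}^{1/2}y\Omega\|^2=d_Y\,\omega\Phi_Y(yy^*)\qquad(y\in\mathcal A(I)).\tag{4}$$

This remains true for twisted $Y$. Indeed, the right side is the form of $d_Y$ times the spatial derivative of $\omega\Phi_Y$ with respect to the vacuum state of $\mathcal A(I')$. The unitary groups of the two operators act in the same way on $Y(\mathcal A(I))$ and on $\mathcal A(I')$. By irreducibility, the operators differ by a constant $c_I>0$. Möbius covariance shows that $c_I$ is independent of $I$, and Kosaki's definition of the index gives $c_{I'}=1/c_I$. So $c_I=1$.

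Localise $\bar Y$ in $I$ and take a standard $r\in{\rm Hom}(1,\bar YY)$. By (4), the closure $\mathcal S_Y$ of $y\Omega\mapsto\bar Y(y^*)r\Omega$ satisfies $\mathcal S_Y^*\mathcal S_Y=\Delta_{Y,I}$. The conjugate equations give $\mathcal S_{\bar Y}=\mathcal S_Y^{-1}$. Polar decomposition therefore gives an antiunitary $J_Y$ with
$$\bar Y(y^*)r\Omega=\Delta_{\bar Y,I}^{-1/4}J_Y\Delta_{Y,I}^{1/4}y\Omega.\tag{5}$$

Divide the circle into consecutive intervals $I_1,\dots,I_4$, with the cut point inside $I_4$. Set
$$M=\mathcal A(I_1)\vee\mathcal A(I_3),\qquad P=\mathcal A(I_2)\vee\mathcal A(I_4).$$
Both are spatial tensor products, and $M\vee P=B(H)$. There are unique conditional expectations $E:P'\to M$ and $E':M'\to P$. Let $\varphi=\omega\otimes\omega$ on $M$, and let $s_0$ be the parameter in (3) for $I_1\subset I_3'$.

Let $X$ be irreducible, $g$-twisted and localised in $I_1$, and write $d=d_X$. Localise $Y\cong\bar X$ in $I_3$ and take an isometry $a\in{\rm Hom}(1,XY)$. Then
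$$am=\theta(m)a\quad(m\in M),\qquad ap=\hat g(p)a\quad(p\in P),\tag{6}$$
where $\theta=Xg^{-1}\otimes Y$ and $\hat g=g^{-1}\otimes1$. By strong additivity, every solution of (6) is a multiple of $a$.

Let $\mathcal R$ be the commutant of $\{p\oplus\hat g(p):p\in P\}$ on $H\oplus H$. Both of its diagonal corners are $P'$. We place $a$ in the lower left corner and $M$ in the lower right corner. Give $\mathcal R$ the functional $\varphi E\oplus\varphi E$, with density $h$.

**Annulus Lemma.** *We have $E(aa^*)=d^{-2}$. The spaces $a^*Mh^{1/2}$ and $h^{1/4}a^*Mh^{1/4}$ have the same closure $\mathcal L$ in $L^2(\mathcal R)$. There is a unitary from $\mathcal L$ onto $H_X\otimes H_Y$ with*
$$h^{1/4}a^*xyh^{1/4}\mapsto d^{-1}\,\Delta_{X,I_1}^{1/4}x\Omega\otimes\Delta_{Y,I_3}^{1/4}y\Omega$$
*for $x\in\mathcal A(I_1)$ and $y\in\mathcal A(I_3)$. It carries the functional $a^*xy\mapsto\omega(a^*xy)$ to*
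$$\zeta\otimes\zeta'\mapsto d^{1/2}\langle J\zeta',B\zeta\rangle,$$
*where $J$ is antiunitary and $B$ is the operator (3) on $H_X$. In particular this functional has squared norm $d\,{\rm Tr}_X\,e^{-2s_0L_0}\le\infty$ on $\mathcal L$.*

**Proof.** Let $\iota$ be the inclusion $M\subset P'$, and let $v$ be a unitary implementing $\hat g$ on $P$. By (6), $aa^*$ is the projection onto a summand of $\iota\theta$ equivalent to ${\rm Ad}\,v\circ\iota$. Its normalised trace is therefore $1/d(\theta)=d^{-2}$. This trace equals $E(aa^*)$, which is a scalar because $\theta$ is irreducible.

The map $m\mapsto E(a^*ma)$ is a left inverse of $\theta$, so it is the unique one, $\Phi_\theta$. Hence
$$\|a^*mh^{1/2}\|_2^2=d^{-2}\varphi(m^*m),\qquad\|h^{1/2}a^*m\|_2^2=\varphi\Phi_\theta(mm^*).\tag{7}$$

The modular group changes $\theta$ only by inner automorphisms of $M$, namely the Connes cocycle of $\varphi\Phi_\theta$ relative to $\varphi$. By uniqueness in (6), it therefore preserves $a^*M$. So the closure $\mathcal L$ of $a^*Mh^{1/2}$ reduces the modular operator, and $a^*Mh^{1/2}$ is a core for its square root on $\mathcal L$.

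By (7), the map $a^*mh^{1/2}\mapsto d^{-1}m(\Omega\otimes\Omega)$ is unitary. By (7) and (4), it carries the modular operator to $\Delta_{X,I_1}\otimes\Delta_{Y,I_3}$. Taking fourth roots proves the first assertions.

Finally, localise $\bar Y$ in $I_3$ and write $a=d^{-1/2}ur$, where $u\in{\rm Hom}(\bar Y,X)$ is unitary. Since $y^*u=u\bar Y(y^*)$, equations (5) and (3) give
$$\begin{aligned}\omega(a^*xy)&=d^{-1/2}\langle u\bar Y(y^*)r\Omega,x\Omega\rangle\\&=d^{-1/2}\langle uJ_Y\Delta_{Y,I_3}^{1/4}y\Omega,\Delta_{X,I_3'}^{1/4}x\Omega\rangle\\&=d^{-1/2}\langle uJ_Y\Delta_{Y,I_3}^{1/4}y\Omega,B\Delta_{X,I_1}^{1/4}x\Omega\rangle.\end{aligned}$$
Kaplansky's density theorem passes from finite sums of products $xy$ to all of $M$. ∎

For $g=1$ we can omit the matrices and take $\mathcal R=P'$. Kawahigashi, Longo and Müger show that $P'=\sum_\lambda a_\lambda^*M$, and that the spaces $\mathcal L_\lambda$ give an orthogonal decomposition of $L^2(P')$. The case $\lambda=0$ and the theorem of Henriques and Tener show that $\omega$ is square integrable on $M$. The same statements hold with $M$ and $P$ interchanged.

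**6. THE RECTANGLE.** We need diffeomorphisms that are piecewise smooth but only $C^2$. They lie in the Sobolev group $\mathcal D^p$ for $3<p<7/2$. Carpi, Del Vecchio, Iovieno and Tanimoto prove the following.

- The projective representation $U$ extends continuously to $\mathcal D^p$, and the net remains covariant.
- For $\gamma\in\mathcal D^p$ and a smooth vector field $v$, the stress tensor satisfies $U(\gamma)T(v)U(\gamma)^*=T(\gamma_*v)+{\rm const}$.

Here $T(v)$ is essentially self-adjoint on ${\rm Dom}\,L_0$ for every real, piecewise smooth $C^1$ field $v$ (Carpi and Weiner). By smooth approximation, $U(\gamma)$ commutes with automorphisms and lies in $\mathcal A(I)$ when $\gamma$ is supported in $I$. Consequently conjugation by any $U(\gamma)$ preserves the class of each twisted representation.

Fix $t>0$ and regard the circle as the perimeter of a rectangle whose sides $I_1,I_2,I_3,I_4$ have lengths $1,t,1,t$. On a side of length $l$, let $x$ be arc length measured from the midpoint, and put $y=\pi x/l$. With $R=e^{\pi t/2}$, define three vector fields, by their coefficients of $\partial_x$, and a map $\alpha_1$ onto the circle $\mathbb R\cup\{\infty\}$:
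$$\begin{array}{c|cccc}&I_1&I_2&I_3&I_4\\\hline f&\frac1\pi\cos y&-\frac t\pi\cos y&\frac1\pi\cos y&-\frac t\pi\cos y\\ v_1&\sin y&1&-\sin y&-1\\ v_2&1&-\sin y&-1&\sin y\\ \alpha_1&R^{-1}\tan\frac y2&e^{ty}&-R\cot\frac y2&-e^{-ty}\end{array}$$

The field $f$ is $C^2$, and $v_1,v_2$ are $C^1$. On each side one checks that $[f,v_1]=v_2$ and $[f,v_2]=v_1$. So the flow $\gamma_s$ of $f$ lies in $\mathcal D^p$ and satisfies
$$(\gamma_s)_*v_2=\cosh s\;v_2-\sinh s\;v_1.\tag{8}$$

The map $\alpha_1$ is continuous and carries $v_1$ to the Möbius field $\pi z\partial_z$. Since $v_1$ is $C^1$ and nonzero at the corners, $\alpha_1$ is a $C^2$ diffeomorphism. It sends $I_1$ to $(-R^{-1},R^{-1})$ and $I_3'$ to $(-R,R)$. On $I_1$ and on $I_3$ it conjugates $\gamma_s$ to the dilation $\delta(s)$ of the image interval.

Define $\alpha_2$ in the same way, starting from $I_2$ and replacing $t$ by $1/t$. It carries $v_2$ to a multiple of $z\partial_z$. On $I_2$ and on $I_4$ it conjugates $\gamma_s$ to $\delta(-s)$.

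Put $\Omega_j=U(\alpha_j)^*\Omega$, with vector state $\omega_j$. From now on $\varphi$ denotes the product of the restrictions of $\omega_1$ to $\mathcal A(I_1)$ and $\mathcal A(I_3)$. Likewise $\psi$ is the product state on $P$ defined by $\omega_2$. After conjugation by $U(\alpha_j)$, Section 5 applies to
$$(M,\varphi,\omega_1)\ \text{ with }s_0=\pi t,\qquad(P,\psi,\omega_2)\ \text{ with }s_0=\pi/t.$$
Let $\Delta$ be the spatial derivative of $\varphi E$ with respect to $\psi$. Let $\tilde\Delta$ be that of $\varphi$ with respect to $\psi E'$.

**Rectangle Lemma.** *$\tilde\Delta$ is a positive multiple of $\Delta$, and $\Delta^{1/4}\Omega_2=\beta\Omega_1$ for some $\beta\ne0$.*

**Proof.** By the Bisognano–Wichmann theorem, $U(\gamma_{-2\pi s})$ acts on $M$ as $\sigma^\varphi_s$ and on $P$ as $\sigma^\psi_{-s}$. So do $\Delta^{is}$ and $\tilde\Delta^{is}$. Since $M\vee P=B(H)$, the three unitaries agree up to phases. This proves the first assertion.

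The state $\omega_2$ is square integrable on $P$. By the Crossing Lemma for $P'$, the vector $\zeta=\Delta^{1/4}\Omega_2$ is defined, and it is nonzero.

The vacuum is annihilated by Möbius fields. By (8), $\Delta^{is}\Omega_2$ is therefore an eigenvector of $T(\cosh2\pi s\;v_2+\sinh2\pi s\;v_1)$ for real $s$. For $\eta\in{\rm Dom}\,L_0$, put
$$A_\eta(s)=\cosh2\pi s\,\langle T(v_2)\eta,\Delta^{is}\Omega_2\rangle+\sinh2\pi s\,\langle T(v_1)\eta,\Delta^{is}\Omega_2\rangle,$$
$$B_\eta(s)=\langle\eta,\Delta^{is}\Omega_2\rangle.$$
These functions are continuous on the strip $-\frac14\le{\rm Im}\,s\le0$ and holomorphic inside it. The identity $A_\eta B_{\eta'}=A_{\eta'}B_\eta$ holds on the real axis, and hence at $s=-i/4$, where $\cosh2\pi s=0$.

Choose $\eta'$ with $\langle\eta',\zeta\rangle\ne0$. It follows that
$$\langle T(v_1)\eta,\zeta\rangle={\rm const}\cdot\langle\eta,\zeta\rangle\quad\text{for all }\eta.$$
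By essential self-adjointness, $\zeta$ is an eigenvector of $T(v_1)$. So $U(\alpha_1)\zeta$ is an eigenvector of a Möbius dilation group. The matrix coefficients of the Möbius group on $\Omega^\perp$ vanish at infinity, so this vector is a multiple of $\Omega$. ∎

**7. THE TRANSFORMATION OF CHARACTERS.** We now prove Theorem A(b). With $X$, $d$ and $a$ as in Section 5, we compute in two ways the norm of the functional
$$F(m)=\langle\Delta^{1/4}\Omega_2,m\Delta^{1/4}a\Omega_2\rangle\qquad(m\in M).$$

(a) *The first computation.* Apply the Crossing Lemma to the algebra $\mathcal R$ on $H\oplus H$, with $\psi$ on $\mathcal R'\cong P$. Since $\psi\hat g=\psi$, the spatial derivative is $\Delta\oplus\Delta$, and the vector $\Omega_2\oplus\Omega_2$ is regular. Hence so is its image $0\oplus a\Omega_2$ under $a$, and $F$ is well defined.

By the Rectangle Lemma, $|\beta|^2$ times the vector functional of $\Omega_1\oplus\Omega_1$ on $\mathcal R$ is square integrable, say with density $\eta=\eta^*$. Moreover
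$$F(m)={\rm tr}(a\eta\,h^{1/4}mh^{1/4})={\rm tr}(\eta\,h^{1/4}mh^{1/4}a).$$

By the Annulus Lemma, the projection of $\eta$ onto $\mathcal L$ has squared norm $|\beta|^4d\,{\rm Tr}_X\,e^{-2\pi tL_0}$. In particular this trace is finite, for every $X$ and every $t$.

The elements $h^{1/4}mh^{1/4}$ are dense in $\overline{h^{1/2}M}$, which is isometrically $L^2(M)$ because $E$ preserves the state. By (7), $z\mapsto d\,za$ is a unitary from this space onto $\{z^*:z\in\mathcal L\}$. Therefore
$$\|F\|^2=|\beta|^4\,d^{-1}\,{\rm Tr}_X\,e^{-2\pi tL_0}.\tag{9}$$

(b) *The second computation.* For each untwisted $\lambda$, take an isometry $b\in{\rm Hom}(1,\lambda\bar\lambda)$. Here $\lambda$ is localised in $I_2$, and $\bar\lambda$ in the part of $I_4$ between $I_3$ and the cut point. The spaces $b^*P$ span $M'$.

Since $\bar\lambda$ acts trivially on $a$, we have $ba=\lambda(a)b$. Thus $a^*ba=d^{-1}w_X(\lambda)b$. By (6), for $x\in\mathcal A(I_2)$ and $y\in\mathcal A(I_4)$,
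$$a^*(b^*xy)a=d^{-1}\,b^*\,w_X(\lambda)^*g(x)\,y.$$

Now conjugate by $U(\alpha_2)$, so that the Annulus Lemma applies to $b$. We have $w_X(\lambda)^*g(x)\Omega=W_X(\lambda)^*x\Omega$, and $W_X(\lambda)$ commutes with the Möbius group on $H_\lambda$. So on the summand $H_\lambda\otimes H_{\bar\lambda}$ of $L^2(M')$, the vector functionals of $\Omega_2$ and $a\Omega_2$ are
$$\zeta\otimes\zeta'\mapsto d_\lambda^{1/2}\langle J\zeta',B\zeta\rangle\qquad\text{and}\qquad\zeta\otimes\zeta'\mapsto d^{-1}d_\lambda^{1/2}\langle J\zeta',BW_X(\lambda)^*\zeta\rangle.$$

By (a), each $B$ is Hilbert–Schmidt. Both vectors are therefore regular for the algebra $M$, with $\psi E'$ on its commutant. Apply the Crossing Lemma to this pair, using that $\tilde\Delta$ is a multiple of $\Delta$. This gives
$$\|F\|^2={\rm const}\cdot d^{-1}\sum_\lambda d_\lambda\,{\rm Tr}_{H_\lambda}\,W_X(\lambda)e^{-2\pi L_0/t},\tag{10}$$
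with a positive constant independent of $g$ and $X$. The sum is real, so the order of the inner product is immaterial.

Comparing (9) and (10), there is a number $C(t)>0$, depending only on $\mathcal A$ and $t$, such that
$$\chi_X(it)=C(t)\sum_\lambda S^g_{X\lambda}\,\chi_\lambda(g,i/t)\tag{11}$$
for all $g$ and $X$.

(c) *The constant is $1$.* Apply (11) twice with $g=1$. Since $S^2$ is charge conjugation, which fixes the vacuum,
$$C(t)C(1/t)=1.$$
The vacuum case of (11) shows that the constant belonging to $\mathcal A\otimes\mathcal A$ is $C(t)^2$.

Now apply (11) to the flip of $\mathcal A\otimes\mathcal A$, whose two-interval index is $D^2$. By Theorem A(a) and fact (iii), the $T_\lambda$ exhaust the irreducible twisted representations. Multiply by their dimensions, sum, and use (2). The vacuum trace with the flip inserted is $\chi_0(2i/t)$, so
$$\sum_\lambda d_\lambda D^{1/2}\chi_\lambda(it/2)=C(t)^2D\,\chi_0(2i/t).$$
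By (11) for $\mathcal A$, the left side equals $D\chi_0(2i/t)/C(2/t)=DC(t/2)\chi_0(2i/t)$. Hence $C(t/2)=C(t)^2$. Combining the two functional equations,
$$C(t/2)=C(t)^2=C(1/t)^{-2}=C(2/t)^{-4}=C(t/2)^4.$$
Thus $C=1$. Analytic continuation from the imaginary axis completes the proof of Theorem A. ∎

**Proof of the Corollary.** The first statement is the case $g=1$.

By the spin–statistics theorem of Guido and Longo, $\Theta={\rm diag}(e^{2\pi ih_\lambda})$ is the matrix of statistics phases. Rehren's relations show that $(S\Theta)^3$ is $z=D^{-1/2}\sum d_\lambda^2e^{2\pi ih_\lambda}$ times a permutation matrix fixing the vacuum. Translation of $\tau$ by $1$ acts on the characters by $e^{-2\pi ic/24}\Theta$. The map $\tau\mapsto-1/(\tau+1)$ has order three, so $ze^{-2\pi ic/8}=1$.

Finally $h_\lambda>0$ for $\lambda\ne0$. So the vacuum term dominates (11) as $t\downarrow0$, and $S^g_{X0}/S_{00}=d_X$. ∎

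**8. LOCAL TWISTED LOOP GROUPS.** Let $\mathcal A$ now be the net of $LG$ at level $\ell$. It is completely rational, and its irreducible representations are the positive energy representations $H_\lambda$ (Henriques; Tener; Gui, Theorem I). The stabiliser $\Gamma_\lambda$ acts on $H_\lambda$, fixing the highest weight vector. We take $u_\lambda$ to be the resulting representation of $G\rtimes\Gamma_\lambda$.

**Gluing property.** *Every irreducible $\sigma$-twisted representation of $\mathcal A$ is one of the $\mathcal K_\mu^\sigma$, and its $L_0$ is the Sugawara operator. Inequivalent representations give different $\mu$.*

**Proof.** We adapt Henriques' description of the loop group as a colimit. Cover the circle by small arcs $J_1,\dots,J_n$, of which only neighbours meet and whose overlaps have disjoint closures. Let $G_j\subset L^\sigma G$ consist of the loops supported in $J_j$. The twisted representation gives a projective representation of each $G_j$.

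These respect the conjugation action of $G_i$ on $G_j$, since any two of the arcs lie in a common interval. So every word in the $G_j$ can be reordered as $\delta_1\cdots\delta_n$, with $\delta_j\in G_j$, without changing its projective image. Suppose this product is $1$. Then each $\delta_j$ splits into two factors supported in the overlaps, and in each overlap the two factors cancel. Hence the image is trivial.

A loop near the identity has the form $\exp Z=\prod_j\exp(\phi_jZ)$, where $(\phi_j)$ is a partition of unity. Since $L^\sigma G$ is connected, we obtain a continuous projective representation of the whole group. It is irreducible, of level $\ell$ and of positive energy. By Theorem A its energy spaces are finite dimensional. So it is some $\mathcal K^\sigma_\mu$.

The Sugawara construction implements the same action of the universal cover of the Möbius group. That group has no nontrivial characters, so the two implementations agree. The last assertion holds because the local loop groups generate the local algebras. ∎

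**Inner twists.** *The gluing property holds for every $g\in G\sigma$. The fusion multiplicities of the resulting representations depend only on $\sigma_1,\sigma_2$ and the labels.*

**Proof.** Let $q$ be a smooth $G$-valued function on the cut circle, equal to $x$ on the left and to $1$ on the right. Then ${\rm Ad}\,q$ defines an invertible $x$-twisted endomorphism. The map $X\mapsto X\circ{\rm Ad}\,q$ is an equivalence from $\sigma$-twisted to $\sigma x$-twisted representations. On loop groups it is the identification by a path used in Section 2.

Suppose $X_i$ is $\sigma_i$-twisted, and localise $q_1$ to the left of $X_2$. Fact (i) gives
$$X_1\,{\rm Ad}\,q_1\;X_2\,{\rm Ad}\,q_2=X_1X_2\,{\rm Ad}(\sigma_2^{-1}(q_1)q_2),$$
which proves the second assertion. ∎

**9. FUSION RULES.** Let $L\subset(\mathfrak t^\sigma)^*$ be the image under $\kappa$ of the orthogonal projection of $Q^\vee$ onto $\mathfrak t^\sigma$. Put $|v|^2=\langle v,\kappa^{-1}v\rangle$. For $g=\exp(2\pi\xi)\sigma$ with $\xi\in\mathfrak t^\sigma$, the Weyl–Kac formula expresses $\chi_{\mathcal K^g_\mu}(it)$ as
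$$\sum_{w\in\mathcal W,\,m\in L}\varepsilon(w)\exp\big(-\pi t\,|w(\mu+\rho_K)+m+\kappa\xi|^2\big),\tag{12}$$
divided by the same expression at level $0$.

We use the Kac–Peterson transformation law. It states that $\Sigma^\sigma$ is a square unitary matrix and that
$$\chi_{\mathcal K^g_\mu}(-1/\tau)=\sum_{\sigma\lambda=\lambda}\Sigma^\sigma_{\mu\lambda}\,\chi_\lambda(g,\tau).\tag{13}$$
This is Poisson summation in (12), combined with the twining character formula of Fuchs, Schellekens and Schweigert; see Chapter 13 of Kac's book and Birke, Fuchs and Schweigert. A cycle of $n$ simple factors reduces to a single factor on a circle $n$ times as long. The opposite orientation convention conjugates all the $\Sigma^\sigma$ simultaneously, which does not affect Theorem B. Weyl's denominator formula gives $\Sigma^\sigma_{\mu0}>0$.

**Proof of Theorem B.** The points $w(\mu+\rho_K)+m$ are distinct for distinct triples $(\mu,w,m)$. For $\xi$ outside a countable union of hyperplanes, all the exponents in (12) are therefore distinct. The characters of the $\mathcal K^g_\mu$ are then linearly independent, and by (13) so are the functions $\chi_\lambda(g,\cdot)$.

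Call such $g$, and their conjugates under $G$, *generic*. Both sides of (13) are invariant under conjugation. Every element of $G\sigma$ is conjugate to some $\exp(2\pi\xi)\sigma$, and almost every element is generic.

Let $g$ be generic and let $X=\mathcal K^g_\mu$ be a twisted representation of the net. Comparing (13) with Theorem A(b) gives
$$S^g_{X\lambda}=\Sigma^\sigma_{\mu\lambda}.$$
In particular $d_XD^{-1/2}=\Sigma^\sigma_{\mu0}$. Now $\sum_Xd_X^2=D$, while $\sum_\mu(\Sigma^\sigma_{\mu0})^2=1$ with every term positive. So every $\mu$ occurs. The case $\sigma=1$ gives $S_{0\lambda}=\Sigma^1_{0\lambda}$, and the index formula follows. Inner twists extend these conclusions to all $g$.

Choose $g_1\in G\sigma_1$ and $g_2\in G\sigma_2$ so that $g_1$, $g_2$ and $g_1g_2$ are all generic. Theorem A(c) gives the fusion rule for this pair, and inner twists give it for every pair.

The subfactors are irreducible by strong additivity. They have finite depth because all powers of $X\bar X$ are untwisted. ∎

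For simple $G$ and $\sigma\ne1$, write $k=\ell+h^\vee$. Weyl's denominator formula makes the index explicit:
$$d(\mathcal K_\mu)=\Big(\frac{n_1}{n_\sigma}\Big)^{1/2}\ \frac{\prod_{\alpha\in\Phi_+(K)}2\sin(\pi\langle\mu+\rho_K,\alpha^\vee\rangle/k)}{\prod_{\alpha\in\Phi_+(G)}2\sin(\pi\langle\rho,\alpha^\vee\rangle/k)},$$
where $\Phi_+$ denotes the positive roots. At level one this gives $\sqrt3$ for $SU(3)$, $\sqrt2$ for $SU(4)$, and $2$ for triality.

When $\sigma_1=1$, the ratio $\Sigma^1_{\lambda\lambda'}/\Sigma^1_{0\lambda'}$ is a value of the character of the $G$-module $V_\lambda$. The entry $\Sigma^\sigma_{\mu\lambda'}$ is alternating in $\mu+\rho_K$ under $\mathcal W\ltimes L$. Hence the multiplicity of $\mathcal K_\nu$ in $H_\lambda\boxtimes\mathcal K_\mu$ takes the Kac–Walton form
$$\sum_w\varepsilon(w)\dim{\rm Hom}_{\mathfrak k}(V^K_{w\cdot\nu},V_\lambda\otimes V^K_\mu).\tag{14}$$
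The sum is over those $w\in\mathcal W\ltimes L$ for which $w\cdot\nu=w(\nu+\rho_K)-\rho_K$ is dominant.

Finally take $G=SU(2N)$ and $K=Sp(N)$, with $N\ge2$. Then $\rho_K=(N,\dots,1)$, and $L$ is $\ell+2N$ times the lattice of integer vectors with even sum. The permitted signatures are those with $\mu_1+\mu_2\le\ell$. Thus (14) is Sundaram's tensor product rule, corrected by reflection in the wall $\mu_1+\mu_2=\ell+1$.

The reflected terms cannot simply be discarded, as a literal reading of the rule in Wassermann's announcement would suggest. At level one, $\Lambda^2\mathbb C^{2N}\otimes V^K_{(1)}$ contains $V^K_{(1)}$ twice, although $H_{\Lambda^2}$ has dimension one. The summand $V^K_{(2,1)}$ cancels the second copy.

His Cartan–Helgason formula holds as stated. Since $\Sigma^\sigma$ is real here, the multiplicity of $H_f$ in $\mathcal K_0\boxtimes\mathcal K_0$ is (14) with $\lambda=f$ and $\mu=\nu=0$. For $w\ne1$, a dominant $w\cdot0$ has first coordinate at least $\ell+1$, because a nonzero vector with even sum has either two nonzero entries or an entry of size at least two. The weights of $V_f$ restricted to $Sp(N)$ have coordinates at most $f_1-f_{2N}\le\ell$. So only $w=1$ contributes, the multiplicity is the dimension of the $K$-invariants in $V_f$, and
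$$\mathcal K_0\boxtimes\mathcal K_0=\bigoplus_{f_1=f_2,\ f_3=f_4,\ \dots}H_f,$$
where $f$ runs over the signatures of level $\ell$.
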